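\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\aj}{\mathrm{aj}}
\newcommand{\AJ}{\mathrm{AJ}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}

\title{Specialization and the $\ell$-adic Abel--Jacobi invariants of flat bundles}
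\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We use specialization to finite fields to study the Chern classes of a flat bundle on a smooth projective variety in characteristic $0$. We show that, for every prime $\ell$, their $\ell$-adic Abel--Jacobi invariants vanish in all codimensions $m\geq 2$. This is the $\ell$-adic analogue of Reznikov's theorem.
\end{abstract}

\section{Introduction}

In \cite{bloch}, Bloch conjectured that the Chern classes $c_m(E)$, $m\geq 2$, of a flat bundle $E$ on a smooth complex projective variety $X$ are torsion in Deligne cohomology. Equivalently, their Abel--Jacobi invariants are torsion points of the intermediate Jacobians. Reznikov proved this in \cite{rez}. (The statement is false for $m=1$, since every point of $\mathrm{Pic}^0(X)$ is a flat line bundle.)

When $X$ and $E$ are defined over a field $F$, there is a second Abel--Jacobi invariant for each prime $\ell$,
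\[
\AJ_\ell(c_m(E))\in \Ho^1\bigl(F,\Ho^{2m-1}(X_{\bar F},\Q_\ell(m))\bigr).
\]
If $F$ is a number field, Beilinson's conjectures and Reznikov's theorem together predict that $c_m(E)$ is torsion in the Chow group, and hence that these invariants are zero. But no general way is known of passing from the complex Abel--Jacobi map to the $\ell$-adic one. Esnault and Harris \cite{eh} discuss this prediction. They prove that the rational Chern classes of flat automorphic bundles on projective Shimura varieties vanish in continuous $\ell$-adic cohomology, using Hecke operators. To our knowledge, the vanishing of $\AJ_\ell(c_m(E))$ for general flat bundles has remained open.

The main result of this article (Theorem \ref{thm:main}) is that
\[
\AJ_\ell(c_m(E))=0\qquad\text{for all } m\geq 2 \text{ and all primes }\ell,
\]
whenever $E$ is a bundle with an integrable connection on a smooth projective variety over a field of characteristic $0$. The same holds for semistable Higgs bundles with vanishing rational Chern classes.

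Our starting point is the method of Hutchinson \cite{hut:rbl}. He studies $\Ho_3(\SL_2(F),\Z)$, for a global field $F$, through specialization homomorphisms to the pre-Bloch groups $\mathcal{P}(\F_q)$ of the residue fields. Up to $2$-torsion, $\mathcal{P}(\F_q)$ is only a cyclic group of order $q+1$. Nevertheless, the specializations at all places, taken together, carry global information: they show that $\Ho_3(\SL_2(F),\Z)$ is not finitely generated. Reduction to finite fields is also used in \cite{cgz} to compare two maps on $K_3$ of a number field.

We apply this method to the cycles which a projective variety defines in the homology of $\GL_n$, and we pay attention to the \emph{orders} of their specializations. There are three steps.
\begin{enumerate}
\item A representation $\rho:\pi_1(X(\C))\to\GL_n(\F_q)$ and a class $z\in \Ho_{2m-1}(X(\C),\Z)$ give an element of a cyclic group of order $q^m-1$. For $n=m=2$ this includes the Bloch invariant of $\rho_*z$ in $\mathcal{P}(\F_q)[\frac12]$. In large characteristic these elements are specializations of torsion classes, by Reznikov's theorem, and so their orders are bounded (Proposition \ref{prop:bounded}).
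\item The reduction of $E$ modulo a large prime $p$ leads, by the work of Langer and of Lan, Sheng and Zuo, to a Fontaine--Laffaille module, and hence to an $\F_q$-local system in characteristic $0$. We prove that the module and the local system have the same $\ell$-adic Chern classes (Theorem \ref{thm:compare}). This comparison links the algebraic bundle $E$ to the classes in (1).
\item A class in Galois cohomology of nonzero weight whose specializations have bounded order is torsion (Proposition \ref{prop:locglob}).
\end{enumerate}
The passage from flat bundles to local systems through characteristic $p$ has been used by Esnault and Groechenig \cite{eg} to study rigid connections. We need no rigidity here, because the bound in (1) is uniform over all representations.

Steps (1) and (2) also give a statement about Chow groups. There is an integer $N\geq 1$, independent of $p$, such that $N(c_1^2-2c_2)$ of the reduction of $E$ modulo $p$ is killed by a power of $p$ in $\CH^2$, for almost all $p$ (Corollary \ref{cor:chow}). Whether $c_m(E)$ itself is torsion in the Chow group, when $F$ is a number field, remains open; see Remark \ref{rem:limits}.

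\section{Review of Chern Classes and Flows}

\subsection{Preliminaries and notation}

Varieties are geometrically connected, and $\ell$ is a prime invertible on the schemes considered. Cohomology with coefficients in $\Z_\ell(m)$ is continuous \'etale cohomology \cite{jannsen}. For varieties over finite or $p$-adic fields it is the inverse limit of the cohomology with finite coefficients.

For a vector bundle $E$ with Chern roots $x_1,\dots,x_n$ we let
\[
\nu_m(E)=x_1^m+\dots+x_n^m
\]
be the $m$-th Newton class, in $\CH^m$ or in $\Ho^{2m}(-,\Z_\ell(m))$. It is additive, so on a smooth variety it is defined on $K_0$. In \'etale cohomology it is defined, compatibly with pullback, for bundles on simplicial schemes as well. If $\Phi$ is the absolute Frobenius in characteristic $p$, the splitting principle gives
\begin{equation}\label{eq:frob}
\nu_m(\Phi^*E)=p^m\nu_m(E).
\end{equation}

\subsection{The $\ell$-adic Abel--Jacobi map}

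Let $X$ be a smooth projective variety over a field $F$, and put
\[
T=\Ho^{2m-1}(X_{\bar F},\Z_\ell(m))/\text{torsion},\qquad V=T\otimes\Q_\ell .
\]
Let $L^\bullet$ be the Hochschild--Serre filtration on $\Ho^*(X,\Z_\ell(m))$. Thus $L^1$ consists of the classes which vanish on $X_{\bar F}$. The spectral sequence gives homomorphisms
\[
\aj:\ L^1\Ho^{2m}(X,\Z_\ell(m))\to \Ho^1\bigl(F,\Ho^{2m-1}(X_{\bar F},\Z_\ell(m))\bigr)\to \Ho^1(F,T).
\]
If $x$ is torsion on $X_{\bar F}$, choose $t\geq1$ with $tx\in L^1$ and set $\AJ_\ell(x)=\aj(tx)/t\in \Ho^1(F,V)$. For a smooth projective family over a connected normal base $S$, the Leray spectral sequence gives in the same way a map to $\Ho^1(\pi_1(S),T)$, compatible with base change.

Suppose that all Chern classes of $E$ are torsion on $X_{\bar F}$. Since $L^1\cdot L^1\subset L^2$ and $\aj$ kills $L^2$, Newton's identities give
\begin{equation}\label{eq:newton}
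m\cdot\AJ_\ell(c_m(E))=(-1)^{m-1}\AJ_\ell(\nu_m(E)).
\end{equation}

For $b\geq 1$, let $\delta$ denote the connecting map of $0\to\Z_\ell(m)\to\Z_\ell(m)\to\Z/\ell^b(m)\to0$.

\begin{lem}\label{lem:aj}
\begin{enumerate}
\item If $\kappa\in \Ho^{2m-1}(X,\Z/\ell^b(m))$ vanishes on $X_{\bar F}$, then $\delta\kappa\in L^1$ and $\aj(\delta\kappa)=0$.
\item Suppose that $F$ is finite and that $t$ kills the torsion of $\Ho^{2m-1}(X_{\bar F},\Z_\ell)$. Let $x\in L^1\Ho^{2m}(X,\Z_\ell(m))$. If $\aj(x)$ vanishes over a finite extension $F'$ of $F$, then $tx=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The map $\delta$ induces a map of Hochschild--Serre spectral sequences. On the terms $E_2^{1,*}$ it is induced by the geometric Bockstein
\[
\Ho^{2m-2}(X_{\bar F},\Z/\ell^b(m))\to \Ho^{2m-1}(X_{\bar F},\Z_\ell(m)),
\]
whose image is torsion and so maps to $0$ in $T$.

(2) By Deligne's theorem \cite{deligne}, $V$ is pure of weight $-1$. Hence $\Ho^0(F',T)=0$, so $\Ho^1(F,T)\to \Ho^1(F',T)$ is injective and $\aj(x)=0$. Since $F$ is finite,
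\[
L^1\Ho^{2m}(X,\Z_\ell(m))=\Ho^1\bigl(F,\Ho^{2m-1}(X_{\bar F},\Z_\ell(m))\bigr),
\]
and the kernel of the map from this group to $\Ho^1(F,T)$ is killed by $t$.
\end{proof}

\subsection{Invariants of homology classes}

Let $\pi$ be a group, $A$ a $\Z[1/\ell]$-algebra and $\rho:\pi\to\GL_n(A)$ a homomorphism. Then $\rho$ is a vector bundle on the simplicial scheme $B\pi\times\Spec A$. Taking the slant product of $\nu_m(\rho)$ with a class $z\in \Ho_{2m-1}(\pi,\Z)$, as in \cite{soule}, we obtain
\[
e_\ell(\rho,z)\in \Ho^1(\Spec A,\Z_\ell(m)).
\]
This is natural in $A$ and depends only on $\rho_*z\in \Ho_{2m-1}(\GL(A),\Z)$. If $\pi=\pi_1(M)$, we use the same notation for $z\in \Ho_{2m-1}(M,\Z)$.

Let $b_m\in \Ho^{2m-1}(\GL(\C),\R)$ be the Borel class. We use Reznikov's theorem in the following form.

\begin{thm}[{\cite{rez}; see also \cite{soule:bourbaki}}]\label{thm:rez}
Let $M$ be a smooth complex projective variety and let $m\geq 2$. For every $\rho:\pi_1(M)\to\GL_n(\C)$, the class $\rho^*b_m$ is zero in $\Ho^{2m-1}(M,\R)$.
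\end{thm}

(One passes from $\SL_n$ to $\GL_n$ by adding $(\det\rho)^{-1}$, since $b_m$ is additive and vanishes on $\GL_1(\C)$ for $m\geq2$.)

\begin{cor}\label{cor:rez}
Let $M$ and $m$ be as above, let $F$ be a number field, and let $\rho:\pi_1(M)\to\GL_n(F)$. Then $e_\ell(\rho,z)$ is torsion for every $z\in \Ho_{2m-1}(M,\Z)$.
\end{cor}

\begin{proof}
Direct sum makes $\Ho_*(\GL(F),\Q)$ a Hopf algebra. By the Milnor--Moore theorem,
\[
\Ho_{2m-1}(\GL(F),\Q)=\bigl(K_{2m-1}(F)\otimes\Q\bigr)\oplus D,
\]
where $D$ is spanned by products of classes of positive degree. The Borel classes and $\nu_m$ are additive, so both the Borel classes and $e_\ell\otimes\Q$ vanish on $D$. By Borel's theorem \cite{borel}, the classes $b_m$ for the various embeddings $F\to\C$ separate the elements of $K_{2m-1}(F)\otimes\Q$. Theorem \ref{thm:rez} now shows that $\rho_*z\in D$.
\end{proof}

\subsection{Higgs--de Rham flows}\label{sec:flows}

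Let $k$ be a finite field of odd characteristic $p$, let $\XX$ be smooth and projective over $W=W(k)$, and let $X$ be its special fibre. Fix a polarization. Let $C^{-1}$ be the inverse Cartier transform of Ogus and Vologodsky \cite{ov}, normalized using the absolute Frobenius. It is an exact functor from nilpotent Higgs sheaves of level $<p$ to sheaves with integrable connection. On sheaves with zero Higgs field it is $\Phi^*$.

A \emph{flow} is a sequence $(H_i,\nabla_i,\Fil)$, $i\geq 0$, of torsion-free sheaves with integrable connection and Griffiths transverse filtration, with $\Fil^0H_i=H_i$ and $\Fil^{p-1}H_i=0$, together with isomorphisms
\[
C^{-1}(\Gr H_i)\cong (H_{i+1},\nabla_{i+1}).
\]
In particular $[H_{i+1}]=\Phi^*[H_i]$ in $K_0(X)$.

\begin{thm}[{\cite[Section 5]{langer}, \cite{lsz}}]\label{thm:flow}
Let $E$ be a bundle of rank $n\leq p-1$ on $X$ with numerically trivial Chern classes. Suppose that $E$ carries an integrable connection or a Higgs field for which it is slope semistable over $\bar k$. Then, after a finite extension of $k$, there is an eventually periodic flow with $[H_0]=\Phi^*[E]$ in $K_0(X)$.
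\end{thm}

Here $H_0$ is $C^{-1}$ of the graded sheaf of a Simpson filtration on $E$. The periodicity comes from the boundedness of semistable Higgs sheaves.

Suppose that $(H_i)_{i\in\Z/f}$ is a periodic flow. Then $H=\bigoplus_iH_i$ is a Fontaine--Laffaille module killed by $p$, that is, an object of Faltings' category $\mathcal{MF}^\nabla_{[0,p-2]}(\XX)$; see \cite{lsz}. By \cite[Theorem 2.1]{faltings}, the sheaves $H_i$ and $\Gr H_i$ are locally free. If $q=p^f$ and $\F_q\subset k$, then $\F_q$ acts on the Fontaine--Laffaille module $H$, with $\lambda$ acting on $H_i$ as $\lambda^{p^i}$.

\section{Specialization to Finite Fields}

In this section we prove two results which relate torsion classes to the orders of their specializations. They go in opposite directions.

\subsection{The specializations of the cycles of a projective variety}

\begin{prop}\label{prop:bounded}
Let $M$ be a smooth complex projective variety, and let $n\geq1$ and $m\geq2$. There is an integer $N_1\geq1$ such that
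\[
N_1\cdot e_\ell(\rho,z)=0\quad\text{in } \Ho^1(k,\Z_\ell(m))
\]
for every finite field $k$ of characteristic $p\nmid N_1$, every prime $\ell\neq p$, every $\rho:\pi_1(M)\to\GL_n(k)$ and every $z\in \Ho_{2m-1}(M,\Z)$.
\end{prop}

\begin{proof}
The scheme $\mathrm{Hom}(\pi_1(M),\GL_n)$ is of finite type over $\Z$. By generic smoothness and Noetherian induction, after inverting an integer $N_0$ it is the union of finitely many locally closed integral affine subschemes $Y$, each smooth over $\Z$. Any $\rho$ as in the statement, with $p\nmid N_0$, is a specialization of the tautological representation $\rho_Y$ on some $Y$. It is therefore enough to bound the order of
\[
e=e_\ell(\rho_Y,z)\in \Ho^1(Y[1/\ell],\Z_\ell(m))
\]
independently of $\ell$ and $z$.

We first show that $e$ is torsion. A cocycle representing $e$, together with the $m$-th power of the cyclotomic character, is a homomorphism
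\[
\psi:\pi_1(Y[1/\ell])\to\Z_\ell(m)\rtimes\Z_\ell^\times .
\]
Its image $\Gamma$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open. Since $Y$ is normal, $\pi_1(Y_\Q)$ maps onto $\Gamma$. A dense open subset of $Y_\Q$ is finite \'etale over an open subset of an affine space. By Hilbert's irreducibility theorem, applied to the cover defined by the Frattini quotient, there is a closed point $y\in Y_\Q$ whose Galois group maps onto $\Gamma$ (compare \cite[10.6]{serre:mw}). The restriction of $e$ to $y$ is torsion by Corollary \ref{cor:rez}. So a nonzero multiple of the cocycle is a coboundary on $\Gamma$, and $e$ is torsion.

The torsion subgroup of $\Ho^1(Y[1/\ell],\Z_\ell(m))$ is $\Ho^0(Y[1/\ell],\Q_\ell/\Z_\ell(m))$. Let $F_Y$ be the residue field of a fixed closed point of $Y_\Q$. Then this group embeds in the finite group $\Ho^0(F_Y,\Q/\Z(m))$, whose order $w_Y$ does not depend on $\ell$. We take $N_1=N_0\prod_Yw_Y$.
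\end{proof}

\begin{rem}
The group $\Ho^1(\F_q,\Z_\ell(m))$ is the $\ell$-primary part of a cyclic group of order $q^m-1$. For $m=2$ and odd $\ell$, the map $e_\ell$ identifies it with $\Ho_3(\SL_2(\F_q),\Z_\ell)$. When $\ell$ divides $q+1$, this is in turn $\mathcal{P}(\F_q)\otimes\Z_\ell$; see \cite{soule} and \cite{hut:cplx}. Thus the Bloch invariants in $\mathcal{P}(\F_q)[\frac12]$ of the $3$-cycles on $M$ have bounded order in large characteristic. By contrast, Hutchinson shows that the specialization maps from $\Ho_3(\SL_2(\Q),\Z[\frac12])$ reach the whole of $\bigoplus_p\mathcal{P}(\F_p)[\frac12]$.
\end{rem}

\subsection{Classes with specializations of bounded order}

The next argument is of a standard kind. The vanishing which it uses goes back to Serre \cite{serre:cong}.

\begin{prop}\label{prop:locglob}
Let $S$ be an integral scheme, smooth and of finite type over $\Z[1/\ell]$. Let $T$ be a torsion-free lisse $\Z_\ell$-sheaf on $S$, pure of nonzero weight, and let $\beta\in \Ho^1(\pi_1(S),T)$. Suppose that some integer $N\geq1$ kills the image of $\beta$ in $\Ho^1(k(s),T)$ for every closed point $s$. Then $\beta$ is torsion.
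\end{prop}

\begin{proof}
Let $c$ be a continuous cocycle representing $N\beta$, and let $V=T\otimes\Q_\ell$. The set of $g\in\pi_1(S)$ with $c(g)\in(g-1)T$ is closed and stable under conjugation. By hypothesis it contains all Frobenius elements, so by Chebotarev's theorem it is all of $\pi_1(S)$. In particular, $c(g)=0$ whenever $g$ acts trivially on $T$.

Fix a Frobenius element $g_0$. Since the weight is nonzero, $g_0-1$ is invertible on $V$. After changing $c$ by a coboundary with values in $V$, we can assume that $c(g_0)=0$. This does not affect the property just proved.

Let $\Gamma$ be the image of $\pi_1(S)$ in $V\rtimes\GL(V)$ under $g\mapsto(c(g),g)$, and let $\mathfrak g\subset V\oplus\End(V)$ be its Lie algebra. Since $\Gamma$ embeds in $\GL(V)$, we have $\mathfrak g\cap V=0$. The adjoint action of $g_0$ preserves $\mathfrak g$, $V$ and $\End(V)$. It has no eigenvalue common to $V$ and $\End(V)$, because their weights differ. Hence
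\[
\mathfrak g=(\mathfrak g\cap V)\oplus(\mathfrak g\cap\End(V))\subset\End(V).
\]
So $c$ vanishes on an open subgroup of $\pi_1(S)$, and its class in $\Ho^1(\pi_1(S),V)$ is zero.
\end{proof}

\section{Chern Classes of Fontaine--Laffaille Modules}

Throughout this section $k$, $W$, $\XX$ and $X$ are as in Section \ref{sec:flows}, and $K=W[1/p]$. We fix a periodic flow $(H_i)_{i\in\Z/f}$ of rank $n$. We put $q=p^f$ and $G=\GL_n(\F_q)$, and we assume that $\F_q\subset k$. Let $\ell\ne p$ and $m\geq 1$. By proper base change there is a map
\[
\mathrm{sp}:\Ho^*(X,\Z_\ell(m))\cong \Ho^*(\XX,\Z_\ell(m))\to \Ho^*(\XX_K,\Z_\ell(m)).
\]

The standard representation $G\to\GL_n(k)$ is a bundle on $BG\times\Spec k$. Its Newton class is an element
\[
u_m\in \Ho^{2m}\bigl(G\times\Gal(\bar k/k),\Z_\ell(m)\bigr).
\]
This group is finite, because $G$ is finite and $\Ho^*(k,\Q_\ell(m))=0$. An \'etale $\F_q$-local system $\LL$ of rank $n$ on $\XX_K$ defines a homomorphism $\pi_1(\XX_K)\to G\times\Gal(\bar k/k)$. We let $\nu_m(\LL)\in \Ho^{2m}(\XX_K,\Z_\ell(m))$ be the pullback of $u_m$.

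We shall compare $H_0$ with the local system which Faltings attaches to $H=\bigoplus_i H_i$. After tilting, both are restrictions of a single vector bundle.

\subsection{The period map}

By a \emph{test space} we mean a strictly totally disconnected perfectoid space $U=\Spa(R,R^+)$ together with a map to the adic space $\XX_K^{\mathrm{ad}}$; see \cite[Section 7]{scholze}. Every \'etale cover of $U$ splits, and its connected components are of the form $\Spa(C,C^+)$ with $C$ algebraically closed. Since $U$ is a finite disjoint union of pieces lying over affine open subsets of $\XX$, there is a natural map $\Spec R^+\to\XX$.

Let $B=R^{\flat+}$, with Frobenius $\varphi$. The kernel of $B\to R^+/p$ is generated by a nonzero divisor $\varpi$, and $B$ is $\varpi$-adically complete. We have
\[
A_{\mathrm{cris}}(R^+)/(p,\Fil^p)=B/\varpi^p .
\]
For $0\leq j\leq p-1$, the $j$-th filtration step of this ring is generated by $\varpi^j$. Its divided Frobenius is $\varphi_j(\varpi^jy)=\varepsilon^jy^p$, for a unit $\varepsilon$.

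We recall the following from \cite[Section II]{faltings}. Evaluating the crystal $H$ on $B/\varpi^p$ gives a free module $H_U$ of rank $r=nf$, with a filtration and divided Frobenius maps $\varphi_j$. Its formation commutes with base change in $U$, and $H_U/\varpi$ is the pullback of $H$ along $\Spec R^+/p\to X$. It has a basis $e_1,\dots,e_r$ adapted to the filtration, with $e_i$ of degree $w_i\leq p-2$, such that the elements $\varphi_{w_i}(e_i)$ also form a basis. Faltings' local system is given by
\[
D(U)=\mathrm{Hom}_{\Fil,\varphi}(H_U,B/\varpi^p).
\]
The next lemma is essentially contained in \cite{faltings}. We include the calculation, since we need the precise exponent.

\begin{lem}\label{lem:period}
The groups $D(U)$ define an \'etale $\F_p$-local system $D$ of rank $r$ on $\XX_K$. The cokernel of the evaluation map
\[
\alpha:H_U\to D^\vee\otimes_{\F_p}B/\varpi^p
\]
is killed by $\varpi^{p-1}$.
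\end{lem}

\begin{proof}
Let $\Delta=\mathrm{diag}(\varpi^{w_i})$. An element $h\in D(U)$ is determined by the column $x=(h(e_i))_i$. The conditions on $x$ are that it lifts to $\Delta B^r$ and satisfies
\begin{equation}\label{eq:period}
x=Q\,\varphi(\Delta^{-1}x)
\end{equation}
modulo $\varpi^p$, for a fixed matrix $Q\in\GL_r(B)$.

If $x\equiv x'$ modulo $\varpi^c$ with $c\geq p$, then the corresponding right-hand sides agree modulo $\varpi^{p(c-p+2)}$, and $p(c-p+2)>c$. So, by iteration, every solution modulo $\varpi^p$ lifts to a unique exact solution. Writing $x=\Delta y$, we see that $D(U)$ is the set of $y\in B^r$ with $\varphi(y)=Q^{-1}\Delta y$.

Fix a point of the tilt of $U$, and let $\|\cdot\|$ denote the largest absolute value of an entry. Any solution $y$ over $R^\flat=B[1/\varpi]$ satisfies $\|y\|^p\leq\|y\|$ at every point, so it lies in $B^r$. Over $R^\flat$ the equation defines an \'etale $\varphi$-module, which is trivial because \'etale covers of $U$ split. Hence there is a matrix $Y\in\GL_r(R^\flat)$ whose columns form a basis of $D(U)$ over the locally constant $\F_p$-valued functions. This description is compatible with base change. So $D$ is a local system of rank $r$ for the v-topology. It descends to an \'etale local system on $\XX_K^{\mathrm{ad}}$ by \cite[Section 9]{scholze}, and to $\XX_K$ by GAGA.

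From $\varphi(Y^{-1})=Y^{-1}\Delta^{-1}Q$ we obtain $\|Y^{-1}\|^{p-1}\leq|\varpi|^{-(p-2)}$. The matrix of $\alpha$ is the reduction of $P=\Delta Y=Q\varphi(Y)$, up to transposition. Now $\|P^{-1}\|=\|Y^{-1}\|^p$ and $p(p-2)<(p-1)^2$. It follows that $\|P^{-1}\|\leq|\varpi|^{-(p-1)}$ at every point, and so $\varpi^{p-1}P^{-1}$ has entries in $B$.
\end{proof}

The action of $\F_q$ on $H$ makes $\LL=D^\vee$ an $\F_q$-local system of rank $n$, and $\alpha$ is $\F_q$-linear. We take the summands on which $\F_q$ acts through the inclusion $\F_q\subset k\subset B$. This gives a natural map of free $B/\varpi^p$-modules of rank $n$,
\[
\alpha_0:H_{0,U}\to\LL\otimes_{\F_q}B/\varpi^p,
\]
whose cokernel is killed by $\varpi^{p-1}$.

\begin{lem}\label{lem:lattice}
Let $\mathfrak M_U\subset\LL\otimes_{\F_q}B$ be the inverse image of the image of $\alpha_0$. Then $\mathfrak M_U$ is a free $B$-module of rank $n$ whose formation commutes with base change in $U$. There are natural isomorphisms
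\[
\mathfrak M_U/\varpi\cong H_0\otimes R^+/p,\qquad \mathfrak M_U[1/\varpi]\cong\LL\otimes_{\F_q}R^\flat .
\]
\end{lem}

\begin{proof}
Write $\Lambda=\LL\otimes_{\F_q}B$, and lift $\alpha_0$ to a map $\tilde\alpha:B^n\to\Lambda$. We have $\varpi^{p-1}\Lambda\subset\tilde\alpha(B^n)+\varpi^p\Lambda$. By Nakayama's lemma, $\varpi^{p-1}\Lambda\subset\tilde\alpha(B^n)$. Thus $\mathfrak M_U=\tilde\alpha(B^n)$. Moreover $\tilde\alpha$ becomes surjective, and hence bijective, on inverting $\varpi$. So $\tilde\alpha$ is an isomorphism from $B^n$ to $\mathfrak M_U$. This proves freeness, compatibility with base change and the second isomorphism.

Finally $\varpi^p\Lambda\subset\varpi\mathfrak M_U$. Hence $\alpha_0$ induces a map $H_{0,U}/\varpi\to\mathfrak M_U/\varpi$. It is the reduction of $\tilde\alpha$, and so it is an isomorphism.
\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{thm:compare}
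We have $\mathrm{sp}(\nu_m(H_0))=\nu_m(\LL)$ in $\Ho^{2m}(\XX_K,\Z_\ell(m))$.
\end{thm}

\begin{proof}
It is enough to prove this with coefficients in $\Z/\ell^a(m)$, which we omit from the notation. Choose a v-hypercover $U_\bullet\to\XX_K^{\mathrm{ad}}$ by test spaces $U_j=\Spa(R_j,R_j^+)$. By Huber's comparison theorem \cite[Section 3.7]{huber} and cohomological descent \cite[Sections 14 and 15]{scholze}, we have $\Ho^*(\XX_K)\cong \Ho^*(U_\bullet)$. Consider the simplicial schemes
\[
Z=\Spec R_\bullet^+,\qquad Z^\flat=\Spec R_\bullet^{\flat+},\qquad Z_0=\Spec R_\bullet^+/p=\Spec R_\bullet^{\flat+}/\varpi .
\]

The connected components of $\Spec R_j^+/p$ are the spectra of the strictly henselian rings $C^+/p$, indexed by the profinite set $\pi_0(U_j)$. So this scheme has no higher cohomology. The same is true of $\Spec R_j^+$ and $\Spec R_j^{\flat+}$, by Gabber's theorem on henselian pairs \cite{gabber}, and of $U_j$, whose \'etale covers split. In all four cases $\Ho^0$ is the group of locally constant functions on $\pi_0(U_j)$, twisted by the $\ell^a$-th roots of unity. These roots of unity are identified by reduction to $R_j^+/p$. Hence all the maps
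\[
\Ho^*(Z_0)\leftarrow \Ho^*(Z)\to \Ho^*(U_\bullet),\qquad \Ho^*(Z_0)\leftarrow \Ho^*(Z^\flat)\to \Ho^*(U_\bullet)
\]
are isomorphisms, and the two resulting maps $\Ho^*(Z_0)\to \Ho^*(U_\bullet)$ are equal. The last arrow uses the identification of the \'etale sites of $U_j$ and its tilt.

By Lemma \ref{lem:lattice}, the modules $\mathfrak M_{U_j}$ form a vector bundle $\mathfrak M$ on $Z^\flat$. We compute the image of $\nu_m(\mathfrak M)$ in $\Ho^{2m}(U_\bullet)$ in two ways.

First, $\mathfrak M|_{Z_0}$ is the pullback of $H_0$ along $Z_0\to X$, and this map is the reduction of $Z\to\XX$. So the image is $\mathrm{sp}(\nu_m(H_0))$.

Second, the map $\Ho^*(Z^\flat)\to \Ho^*(U_\bullet)$ factors through $\Ho^*(\Spec R_\bullet^\flat)$. On $\Spec R^\flat_\bullet$ the bundle $\mathfrak M$ is $\LL\otimes_{\F_q}R_\bullet^\flat$, the bundle associated to the $G$-torsor of frames of $\LL$. Its Newton class is therefore the pullback of $u_m$ by this torsor together with the $\Gal(\bar k/k)$-torsor coming from $k\subset R_\bullet^\flat$. Under tilting, these are the two torsors on $U_\bullet$ which define $\nu_m(\LL)$. So the image is $\nu_m(\LL)$.
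\end{proof}

\section{Applications: Reductions of Flat Bundles}\label{sec:red}

Let $X$ be a smooth projective variety over a field $F$ of characteristic $0$. We call a vector bundle $E$ on $X$ \emph{admissible} if one of the following holds:
\begin{enumerate}
\item $E$ carries an integrable connection;
\item $E$ carries a Higgs field which is slope semistable over $\bar F$, for some polarization, and the Chern classes of $E$ are torsion in the cohomology of $X_{\bar F}$.
\end{enumerate}
In case (1) the Chern classes are also torsion on $X_{\bar F}$. The connection is automatically slope semistable, since every invariant subsheaf is a flat bundle and so has degree $0$.

In this section $F$ is finitely generated and $E$ is admissible of rank $n$. We spread the data out to a smooth projective family $\cX\to S$ and a bundle $\cE$ on $\cX$, with a relative connection or Higgs field. Here $S$ is integral, smooth and of finite type over $\Z$, with function field $F$.

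The Chern classes of the fibres $\cE_s$ are geometrically torsion in cohomology, by smooth and proper base change. The saturated subsheaves of positive degree of the geometric fibres of $\cE$ form a bounded family, by Grothendieck's lemma, and invariance under the connection or Higgs field is a closed condition on them. So the set of $s$ with $\cE_s$ unstable is constructible, and it does not contain the generic point. After shrinking $S$, we assume that every $\cE_s$ is geometrically slope semistable.

\begin{thm}\label{thm:red}
Let $m\geq2$. After shrinking $S$, there is an integer $N\geq1$ such that
\[
N\cdot\nu_m(\cE_s)=0\quad\text{in }\Ho^{2m}(\cX_s,\Z_\ell(m))
\]
for every closed point $s\in S$ and every prime $\ell$ invertible in $k(s)$.
\end{thm}

\begin{proof}
Choose one complex fibre $M_j$ of $\cX$ over each of the finitely many components of $S(\C)$. Let $t$ be the order of the torsion subgroup of $\bigoplus_j\Ho_*(M_j,\Z)$. It kills the torsion in the $\Z_\ell$-cohomology of every geometric fibre of $\cX$ of characteristic $\neq\ell$. Let $N_1$ be an integer as in Proposition \ref{prop:bounded} which works for all the $M_j$. Shrink $S$ so that $2\,n!\,N_1$ is invertible on it.

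Let $s$ be a closed point of characteristic $p\neq\ell$, and let $x=\nu_m(\cE_s)$. Since $x$ is geometrically torsion, $tx\in L^1$. As $S$ is smooth, $s$ lifts to a $W(k(s))$-point of $S$. Apply Theorem \ref{thm:flow} to the corresponding lift of $\cX_s$, and pass to the periodic part of the flow. We obtain a finite extension $k$ of $k(s)$, a lift $\XX$ of $\cX_s\otimes k$ to $W(k)$, and a periodic flow $(H_i)_{i\in\Z/f}$. By \eqref{eq:frob},
\[
\nu_m(H_0)=p^{am}x\quad\text{over }k
\]
for some $a\geq1$. Enlarging $k$, we can assume that it contains $\F_q$, where $q=p^f$. With $K=W(k)[1/p]$, Theorem \ref{thm:compare} gives
\begin{equation}\label{eq:link}
p^{am}\,\mathrm{sp}(x)=\nu_m(\LL)\quad\text{in }\Ho^{2m}(\XX_K,\Z_\ell(m)).
\end{equation}

The universal class $u_m$ is killed by some $\ell^b$ with $b\geq 1$. So $u_m=\delta\kappa$ for a class
\[
\kappa\in \Ho^{2m-1}\bigl(G\times\Gal(\bar k/k),\Z/\ell^b(m)\bigr).
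\]
Let $\kappa_\LL$ be the pullback of $\kappa$ to $\XX_K$, so that $\nu_m(\LL)=\delta\kappa_\LL$. An embedding $\bar K\to\C$ identifies $\XX_{\bar K}$ topologically with some $M_j$. Let $\rho:\pi_1(M_j)\to G$ be the monodromy of $\LL$, and let $\bar\kappa\in \Ho^{2m-1}(M_j,\Z/\ell^b(m))$ be the restriction of $\kappa_\LL$.

For $z\in \Ho_{2m-1}(M_j,\Z)$, the value $\bar\kappa(z)$ is the slant product $\kappa/\rho_*z$, which lies in $\Ho^0(k,\Z/\ell^b(m))$. Moreover
\[
\delta(\kappa/\rho_*z)=\pm\, u_m/\rho_*z=\pm\, e_\ell(\rho,z).
\]
Here $\delta$ is injective, because $\Ho^0(k,\Z_\ell(m))=0$. So Proposition \ref{prop:bounded} shows that $N_1\bar\kappa(z)=0$ for all $z$. By the universal coefficient theorem, $tN_1\bar\kappa=0$.

Lemma \ref{lem:aj}(1), applied to $tN_1\kappa_\LL$, now gives $\aj(tN_1\nu_m(\LL))=0$ in $\Ho^1(K,T)$. The map $\mathrm{sp}$ is compatible with the Hochschild--Serre spectral sequences, and the inflation map $\Ho^1(k,T)\to \Ho^1(K,T)$ is injective. Since $p$ is a unit in $\Z_\ell$, equation \eqref{eq:link} shows that $\aj(tN_1x)$ vanishes over $k$. By Lemma \ref{lem:aj}(2), $t^2N_1x=0$. We take $N=t^2N_1$.
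\end{proof}

\begin{cor}\label{cor:chow}
Let $N$ and $S$ be as in Theorem \ref{thm:red} for $m=2$. For every closed point $s\in S$ of characteristic $p$, the class
\[
N\bigl(c_1(\cE_s)^2-2c_2(\cE_s)\bigr)\in\CH^2(\cX_s)
\]
is killed by a power of $p$.
\end{cor}

\begin{proof}
The class is $N\nu_2(\cE_s)$. In the notation of the last proof, periodicity and \eqref{eq:frob} give $p^{2a}(p^{2f}-1)\nu_2(\cE_s)=0$ in the Chow group over $k$. Taking the norm to $k(s)$, we see that $\nu_2(\cE_s)$ is torsion. For a smooth projective variety over a finite field, and $\ell\neq p$, the cycle class map to $\Ho^4(-,\Z_\ell(2))$ is injective on the $\ell$-primary torsion of $\CH^2$ \cite{ctss}. So the $\ell$-primary component of $N\nu_2(\cE_s)$ is zero for every $\ell\neq p$.
\end{proof}

\section{The Abel--Jacobi Invariants of Flat Bundles}

We can now combine the bound of the last section with Proposition \ref{prop:locglob}.

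\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety over a field $F$ of characteristic $0$. Let $E$ be an admissible bundle on $X$, for example a bundle with an integrable connection. Then, for every $m\geq2$ and every prime $\ell$,
\[
\AJ_\ell(c_m(E))=0\quad\text{in }\Ho^1\bigl(F,\Ho^{2m-1}(X_{\bar F},\Q_\ell(m))\bigr).
\]
\end{thm}

\begin{proof}
The data are defined over a finitely generated subfield, and $\AJ_\ell$ commutes with extension of the base field. So we can assume that $F$ is finitely generated. Choose $\cX\to S$, $\cE$ and $N$ as in Theorem \ref{thm:red}, and shrink $S$ so that $\ell$ is invertible on it.

The groups $\Ho^{2m-1}(\cX_{\bar s},\Z_\ell(m))/\text{torsion}$ form a lisse sheaf $T$ on $S$, pure of weight $-1$ by \cite{deligne}. Choose $t\geq1$ such that $t\nu_m(\cE)$ vanishes on the geometric generic fibre, and hence on all geometric fibres. The Leray spectral sequence gives a class
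\[
\beta=\aj(t\nu_m(\cE))\in \Ho^1(\pi_1(S),T).
\]
Its specialization at a closed point $s$ is $\aj(t\nu_m(\cE_s))$, which is killed by $N$. By Proposition \ref{prop:locglob}, $\beta$ is torsion. Restricting to the generic point, we obtain $\AJ_\ell(\nu_m(E))=0$. The theorem now follows from \eqref{eq:newton}.
\end{proof}

\begin{rem}
The theorem applies to the Gauss--Manin bundles $R^jg_*\Omega^\bullet_{Y/X}$ of any smooth projective morphism $g:Y\to X$. It also applies to every slope semistable bundle with vanishing rational Chern classes, on taking the zero Higgs field. If $F$ is a finite extension of $\Q_\ell$, it says that the $\ell$-adic Abel--Jacobi invariants vanish in residue characteristic $\ell$ as well, with no assumption on the reduction of $X$.
\end{rem}

\begin{rem}
The hypothesis $m\geq2$ enters only through Corollary \ref{cor:rez}. For $m=1$ the invariant $e_\ell(\rho,z)$ is the $\ell$-primary part of $\det\rho(z)\in\F_q^\times$, whose order is unbounded. This agrees with the fact that a point of infinite order on $\mathrm{Pic}^0(X)$, over a number field, has reductions of unbounded order.
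\end{rem}

\begin{rem}\label{rem:limits}
Theorem \ref{thm:main} says that $c_m(E)$ lies in the step $L^2$ of the filtration on $\Ho^{2m}(X,\Q_\ell(m))$. When $F$ is a number field, Beilinson's conjectures predict that this class is zero, and Esnault and Harris prove that stronger statement for their automorphic bundles. We do not prove it in general. The remaining component is represented by a class in
\[
\Ho^2\bigl(F,\Ho^{2m-2}(X_{\bar F},\Q_\ell(m))\bigr),
\]
and specialization to finite fields, which have cohomological dimension $1$, cannot detect it.
\end{rem}

\end{document}
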